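\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\HH}{\overline{\mathbb H}}
\newcommand{\e}{\mathbf e}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\equal}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\coker}{coker}

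\title[Modular duality for $q$-difference systems]
{Modular duality for holonomic $q$-difference systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper turns the modular transformation of the parameter $q$ into a
functor on {\em all} holonomic systems of $q$-difference equations, in any
number of variables, and proves that this functor is an equivalence.

The problem comes from Cherednik's work \cite{Ch} on global $q$-Whittaker
functions. He regards the functional equation of the theta function as the
prototype of the quantum Langlands correspondence. He expects a functor for
double affine Hecke algebras (DAHA) that incorporates $q\mapsto q'$ to take
part in this correspondence, and he predicts a theory at $|q|=1$ resembling
that of mock theta functions. We construct such a functor for quantum tori
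and for the nil-DAHA, the algebra behind the $q$-Whittaker functions. The
case $|q|=1$ is included, with no Diophantine condition.

\subsection{Results and applications}
Let $\tau=b^2$, where $\Re b>0$ and $\tau\notin\Q$. Let $A$ be the algebra
generated by the functions $e^{\pm2\pi bx_j}$ and the translations
$x_j\mapsto x_j\pm ib$ for $1\le j\le n$. Let $A'$ be the same algebra with
$1/b$ instead of $b$. These are commuting quantum tori with the parameters
$$q=e^{2\pi i\tau},\qquad q'=e^{2\pi i/\tau}.$$
Both act in the dual $\G^*$ of the space $\G$ of entire functions that decay
faster than any exponential in every tube around $\R^n$. For an $A$-module
$M$, that is, a system of $q$-difference equations, the space of solutions
$\Sol(M)=\Hom_A(M,\G^*)$ is therefore an $A'$-module.

\medskip\noindent
{\bf Main Theorem.} {\em If $M$ is holonomic, then $\Sol(M)$ is a holonomic
$A'$-module and $\Ext^i_A(M,\G^*)=0$ for $i>0$. The functor $\Sol$ is an
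anti-equivalence between the categories of holonomic $A$-modules and
holonomic $A'$-modules. Its inverse is $\Hom_{A'}(\,\cdot\,,\G^*)$.}
\medskip

This is Theorem \ref{MAIN}. It has the following consequences.

(a) An element of $\G^*$ that satisfies a holonomic system with the step
$ib$ {\em automatically} satisfies a holonomic system with the step $i/b$.
This is familiar for the Gaussian, for Mordell's integral and for Faddeev's
dilogarithm. It turns out to require no integral formula.

(b) The $\C$-linear category of holonomic $q$-difference modules in $n$
variables depends only on the $SL_2(\Z)$-orbit of $\tau$. For $|q|<1$, it
depends only on the elliptic curve $\C^*/q^{\Z}$ (Corollary \ref{ORBIT}).

(c) The covariant form of the duality commutes with the Fourier transform,
the Gaussians, products, restrictions and summation. Every system of
$q$-hypergeometric origin is therefore self-dual (Corollary \ref{HYPER}).

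(d) For every reduced irreducible root system $R$, the holonomic modules over
the nil-DAHA of $R$ and those over the nil-DAHA of $R^\vee$ at the dual
parameter form equivalent categories (Theorem \ref{LANG}).

\subsection{Earlier work}
The pair $A,A'$ is Faddeev's modular double \cite{Fa}. Its unitary
counterpart is Rieffel's Morita equivalence of noncommutative tori \cite{Ri}.
Joint solutions of two dual systems have been constructed by explicit
integrals in many cases, for instance, for the $q$-Toda chain \cite{KLS,SS}
and the Ruijsenaars system \cite{DKKSS}. Garoufalidis and Wheeler \cite{GW}
introduced modular $q$-holonomic modules and established the modularity of
several hypergeometric examples. For equations of second order in one
variable, the passage to the dual step is the monodromization of Buslaev and
Fedotov \cite{BuF}.

For $n=1$ and $|q|<1$, difference equations are described in terms of sheaves
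on the elliptic curve; see \cite{Sau,RSZ} and the program of Kontsevich and
Soibelman \cite{KS}. We do not regard (b) as new in this case. Statement (b)
is what a Riemann--Hilbert correspondence would predict for $n>1$, where, to
the best of our knowledge, it remains conjectural. For $|q|=1$, even the local
theory in one variable involves small divisors \cite{DV}.

\subsection{Our approach}
We use neither series solutions nor monodromy. The key fact is that the
spaces $\Ext^i_A(M,\G^*)$ have {\em countable dimension}. To prove it, we
exhaust $\G^*$ by Banach spaces defined by piecewise linear growth conditions
in the phase space. The tropical variety of $M$ is isotropic, and each of its
rays carries a $q$-analog of the Bernstein polynomial. Changing the growth
rate along one ray does not affect the cohomology, provided that we avoid a
discrete set of rates determined by this polynomial. The compactness argument
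of Cartan and Serre then shows that the cohomology is finite dimensional.
Once this is known, the Main Theorem follows by pairing with delta-functions
at very general points.

Several tools are borrowed. The $q$-Bernstein polynomials are due to Sabbah
\cite{Sab}. Section 1 is a version of the theory of Bieri--Strebel \cite{BS}
and Brookes--Groves \cite{BG}, combined with the idea of tropical
compactifications \cite{Te}. The weighted spaces are the modulation spaces of
time-frequency analysis \cite{Gr}. Lemma \ref{DESC} adapts the descent
theorem of Lonergan \cite{Lo}.

\subsection{The setting of the paper}
The number $\tau$ is fixed, and roots of unity are excluded. We do not study
the dependence on $\tau$. In particular, the continuation in $\tau$ that is
part of the definition of modularity in \cite{GW} is not claimed. The DAHA is
treated at $t=0$. At $t=1$, it is the crossed product of a quantum torus with
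the Weyl group, and the Main Theorem applies directly. General $t$ is not
covered.

\section{Quantum tori}

\subsection{Main definition}
Let $E=\R^n\oplus\R^n$ with the symplectic form
$$\lan(y,\eta),(y',\eta')\ran=(y,\eta')-(\eta,y').$$
We fix a lattice $L\subset E$ such that $\lan L,L\ran\subset\Q$ and denote
the dual lattice by $L'$. The {\em standard case} is $L=L'=\Z^{2n}$. Put
$\e(u)=e^{2\pi iu}$. For $\theta\in\C\setminus\Q$, the algebra
$\bA(L,\theta)$ has a basis $\{X^\gamma,\ \gamma\in L\}$ with
$$X^\gamma X^\delta=\e(\theta\lan\gamma,\delta\ran/2)\,X^{\gamma+\delta}.$$
It is Noetherian of finite global dimension, and its opposite is
$\bA(L,-\theta)$. We write $X_\mu=X^{(0,\mu)}$ and $\Gamma_\nu=X^{(\nu,0)}$,
so that $\Gamma_\nu X_\mu=\e(\theta(\nu,\mu))X_\mu\Gamma_\nu$.

In this section $A=\bA(L,\theta)$. A module $M$ generated by a finite
dimensional subspace $M_0$ is {\em holonomic} if
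$\dim\sum_{|\gamma|\le k}X^\gamma M_0=O(k^n)$. Holonomic modules are closed
under subquotients and extensions \cite{Sab}.

For a rational Lagrangian subspace $\Lambda\subset E$, the monomials
$X^\gamma$ with $\gamma\in L\cap\Lambda$ span a commutative ring
$O_\Lambda$. Let $\rk_\Lambda N\le\infty$ be the rank of an $A$-module $N$
over $O_\Lambda$. It is additive in exact sequences.

\begin{lemma}\label{BERN}
Let $\gamma_1,\delta_1,\dots,\gamma_m,\delta_m\in L$ be such that
$\lan\gamma_j,\delta_j\ran\ne0$ and vectors with different indices are
orthogonal. Assume that the corresponding monomials act in a vector space
$N\ne0$ over a field $K\supset\C$. Then one can choose
$\epsilon_j\in\{\gamma_j,\delta_j\}$ so that $N$ is not torsion over
$K[X^{\epsilon_1},\dots,X^{\epsilon_m}]$.
\end{lemma}

\begin{proof}
If $N$ is torsion over $K[X^{\gamma_1}]$, then $X^{\gamma_1}$ has an
eigenvector $v$ after an extension of $K$. Since $\theta\notin\Q$, the
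vectors $X^{k\delta_1}v$ have distinct eigenvalues. So $N$ is not torsion
over $K[X^{\delta_1}]$. Having chosen $\epsilon_1$, replace $K$ by
$K(X^{\epsilon_1})$ and $N$ by its localization, and continue.
\end{proof}

Taking $m=n$, we obtain $2^n$ Lagrangian subspaces such that the sum of the
corresponding ranks is positive for every nonzero module. Thus {\em a module
whose ranks all vanish is zero, and a module whose ranks are all finite has
finite length}.

\subsection{Initial forms}
Let $M=A/I$ for a left ideal $I$, and let $w\in E$. The initial form
$\ini_wg$ of $g\in A$ is the sum of its terms $cX^\gamma$ with the greatest
$\lan w,\gamma\ran$. The initial forms of the elements of $I$ span a left
ideal $\ini_wI$.

\begin{lemma}\label{GROB}
There is a finite set $G\subset I$ such that $\ini_wG$ generates $\ini_wI$
for all $w$. If $A/I$ is holonomic, then so is $A/\ini_wI$.
\end{lemma}

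\begin{proof}
This is the usual construction of a universal Gr\"obner basis. For a basis
$\{\gamma_j\}$ of $L$ and a central variable $y$, the elements
$y,\,yX^{\gamma_j}$ generate a graded skew polynomial ring $P\subset A[y]$.
Put $I^h=P\cap I[y]$. For any order on monomials compatible with
multiplication, the ideal of leading monomials of $I^h$ has the same Hilbert
function as $I^h$. It is generated by the leading monomials of finitely many
homogeneous elements of $I^h$. These elements have the same leading monomials
for all nearby orders. Comparing Hilbert functions, we see that they serve
these orders too. The space of orders is compact, so one finite set $G$
serves all orders.

Take an order refining $w$. Then the ideal generated by $\ini_wG$ has the
Hilbert function of $I^h$, and so it equals $\ini_wI^h$. Set $y=1$ and invert
the monomials. This gives the first claim. The equality of the Hilbert
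functions gives the second, because the ball of radius $k$ lies in a
translate of the standard simplex of size $O(k)$.
\end{proof}

Choose a smooth projective fan $\Sigma$ in $E$, with respect to $L'$, that
refines the normal fans of the Newton polytopes of all $g\in G$. For
$\sigma\in\Sigma$, put
$$A_\sigma\equal\mathrm{span}\{X^\gamma:\ \lan w,\gamma\ran\le0
\text{ for all }w\in\sigma\},\qquad M_\sigma\equal A_\sigma\cdot1\subset M.$$
Let $w_1,\dots,w_d\in L'$ be the primitive generators of $\sigma$. Pick
$\epsilon_j\in L$ with $\lan w_i,\epsilon_j\ran=-\delta_{ij}$, and put
$Z_j=X^{\epsilon_j}$. These are normal elements of $A_\sigma$. They generate
an ideal $J_\sigma$, and $A^\sigma=A_\sigma/J_\sigma$ is the quantum torus of
the lattice $L\cap\sigma^\perp$.

\begin{proposition}\label{BFUN}
Let $M=A/I$ be holonomic and $M_\sigma\ne J_\sigma M_\sigma$. Then $\sigma$
is isotropic. For every nonzero $\gamma\in L\cap\sigma$, there is a
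polynomial $f\neq0$ such that $f(X^\gamma)M_\sigma\subset J_\sigma M_\sigma$.
\end{proposition}

\begin{proof}
Take $w$ in the relative interior of $\sigma$. Multiplying by monomials, we
can assume that each $g\in G$ lies in $A_\sigma$ and has the image $\ini_wg$
in $A^\sigma$. Then $M_\sigma/J_\sigma M_\sigma$ is a quotient of
$N=A^\sigma/A^\sigma\ini_wG$, and $A\otimes_{A^\sigma}N=A/\ini_wI$ is
holonomic.

Let $r\le d=\dim\sigma$ be the dimension of $\R\sigma\cap\sigma^\perp$.
Lemma \ref{BERN} applies to $N$ with $m=(2n-d-r)/2$. Hence
$A\otimes_{A^\sigma}N$ grows at least as $k^{d+m}$, where $d+m=n+(d-r)/2$.
This forces $r=d$, so $\sigma$ is isotropic. The element $X^\gamma$ is then
central in $A^\sigma$. If $N$ were not torsion over $\C[X^\gamma]$, the lemma
with $K=\C(X^\gamma)$ would give the growth $k^{n+1}$. Since $N$ is cyclic,
it is killed by some $f(X^\gamma)\ne0$.
\end{proof}

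\subsection{Using the ranks}

\begin{proposition}\label{RANKS}
An $A$-module $N$ is holonomic if and only if $\rk_\Lambda N$ is finite for
all rational Lagrangian subspaces $\Lambda$.
\end{proposition}

\begin{proof}
If $\rk_\Lambda N\ge r$, then $N$ grows at least as $c_\Lambda rk^n$ with
$c_\Lambda>0$. This proves the necessity. Conversely, if the ranks are
finite, then $N$ has finite length, and we can assume that $N=A/I$. By Lemma
\ref{GROB}, the set $\{w:\ini_wI\ne A\}$ is the union of the relative
interiors of certain cones $\sigma\in\Sigma$.

Suppose that one of these cones has dimension greater than $n$. Then
$\dim\sigma^\perp<n$. Choose $\Lambda$ with $\Lambda\cap\sigma^\perp=0$ and
$\gamma\in L$ outside $\Lambda+\sigma^\perp$. A nonzero element supported in
$(L\cap\Lambda)+\Z\gamma$ has a monomial initial form for generic
$w\in\sigma$, so it is not in $I$. Therefore the vectors $X^{k\gamma}\cdot1$
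are independent over $O_\Lambda$, a contradiction.

Thus there is $\Lambda$ that meets each of these cones only at $0$. For every
unit vector $w\in\Lambda$, the ideal $I$ contains an element
$1+\sum c_\delta X^\delta$ with all $\lan w,\delta\ran<0$. By compactness,
finitely many such elements suffice, and $\lan w,\delta\ran\le-c<0$
uniformly. Let $\bar\gamma$ be the image of $\gamma\in L$ in the euclidean
space $E/\Lambda=\Lambda^*$. If $|\bar\gamma|$ is large, take $w$ in the
direction of $\bar\gamma$. This expresses $X^\gamma\cdot1$ in terms of
vectors $X^{\gamma+\delta}\cdot1$ with $|\bar\gamma+\bar\delta|<|\bar\gamma|$.
So $N$ is finitely generated over $O_\Lambda$. Conjugation by monomials
preserves the degree in $O_\Lambda$, and hence $N$ is holonomic.
\end{proof}

\begin{corollary}\label{DUAL}
If $M$ is holonomic, then $\Ext^j_A(M,A)=0$ for $j\ne n$, and
$DM=\Ext^n_A(M,A)$ is a holonomic right module with the same ranks as $M$.
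Thus $D$ is an anti-equivalence between holonomic left and right modules.
\end{corollary}

\begin{proof}
Let $K$ be the field of fractions of $O_\Lambda$ and $A_K,M_K$ the
localizations. Let $Y_1,\dots,Y_n$ be monomials lifting a basis of
$L/(L\cap\Lambda)$. The operators $a\otimes v\mapsto aY_j\otimes Y_j^{-1}v$
define an action of $\Z^n$ in $A_K\otimes_KM_K$. Its Koszul complex is a free
resolution of $M_K$. The dual complex has cohomology only in degree $n$, of
dimension $\dim_KM_K$. This gives the ranks of all $\Ext^j_A(M,A)$. Now use
Lemma \ref{BERN} and Proposition \ref{RANKS}.
\end{proof}

\section{Growth estimates}

From now on, $A=\bA(L,\tau)$ and $A'=\bA(L',1/\tau)$, where $\tau=b^2\notin\Q$
and $\kappa\equal2\pi\Re b>0$.

\subsection{Test functions}
Let $\G=\G_n$ be the Fr\'echet space of entire functions $u$ on $\C^n$ for
which all norms $\sup_{|\Im x|\le N}|u(x)|e^{N|x|}$ are finite. Its dual
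$\G^*$ contains the functions of at most exponential growth on $\R^n$ and the
delta-functions of all complex points. For $z=(y,\eta)\in E\otimes\C$, the
operators
$$\pi(z)u(x)=\e\bigl((\eta,x-y/2)\bigr)\,u(x-y)$$
act in $\G$, and in $\G^*$ by duality. They satisfy
$\pi(z)\pi(z')=\e(-\lan z,z'\ran/2)\,\pi(z+z')$. Therefore
$$X^\gamma=\pi(-ib\gamma)\ \ (\gamma\in L),\qquad
X'^{\,\delta}=\pi(-i\delta/b)\ \ (\delta\in L')$$
define commuting actions of $A$ and $A'$. Explicitly,
$X_\mu=e^{2\pi b(\mu,x)}$ and $\Gamma_\nu u(x)=u(x+ib\nu)$.

The space $\G$ is preserved by the Fourier transform, by real linear
substitutions, and by multiplication by $e^{iQ(x)}$ for real quadratic forms
$Q$. Hence every $s\in Sp(E)$ is implemented by an automorphism of $\G^*$ that
conjugates $\pi(z)$ to $\pi(sz)$.

\subsection{Weighted spaces}
Let $g(x)=2^{n/4}e^{-\pi(x,x)}$ and $g_z=\pi(z)g$ for $z\in E$. Put
$$Vu(z)=u(\bar g_z),\qquad V^*F=\int_EF(z)\,g_z\,dz.$$
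For $u\in\G$, shifting the contour shows that $Vu$ decays faster than any
exponential. Each norm of $g_z$ is $O(e^{C|z|})$. So the inversion formula
$V^*Vu=u$ of \cite{Gr} holds in $\G$, and in $\G^*$ by duality. Moreover,
$Vu$ grows at most exponentially for $u\in\G^*$. Given a Lipschitz function
$m:E\to\R$, define the Banach space
$$\B(m)\equal\{u\in\G^*:\ \sup\nolimits_z|Vu(z)|\,e^{-m(z)}<\infty\}.$$
Thus $\G^*=\bigcup_N\B(N|z|)$.

\begin{lemma}\label{MOD}
(i) The maps $V,V^*$ make $\B(m)$ a retract of $e^mL^\infty(E)$. In
particular, $\B(m_1)+\B(m_2)=\B(\max(m_1,m_2))$ and
$\B(m_1)\cap\B(m_2)=\B(\min(m_1,m_2))$.

(ii) The map $X^\gamma:\B(m)\to\B(m+\kappa\lan\,\cdot\,,\gamma\ran)$ is an
isomorphism.

(iii) The embedding $\B(m-c|z|)\subset\B(m)$ is compact for $c>0$.
\end{lemma}

\begin{proof}
We have $X^\gamma\pi(z')=e^{2\pi b\lan z',\gamma\ran}\pi(z')X^\gamma$.
Hence the kernel of $VX^\gamma V^*$ has the absolute value
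$e^{\kappa\lan z',\gamma\ran}|V(X^\gamma g)(z-z')|$. The last factor decays
faster than any exponential. This gives (ii), and for $\gamma=0$ it gives
(i). The formula $Vu=(VV^*)Vu$ shows that the functions $Vu$ are locally
equicontinuous when $u$ runs over a bounded set, which implies (iii).
\end{proof}

\subsection{Two division lemmas}
Let $0\ne\gamma\in L$. Let $f$ be a Laurent polynomial that contains both
positive and negative powers. We call $a\in\R$ {\em critical} for $f$ if
$a=2\pi\Im\xi$ for a zero $\xi$ of $f(e^{2\pi b\xi})$. The zeros form finitely
many progressions with the step $i/b$, and $\Re(1/b)>0$. So the critical
numbers form a discrete set.

\begin{lemma}\label{WH}
Assume that $[a',a]$ contains no critical numbers. There is an operator $T$
that preserves $\B(m)$ for every $m$ such that
$$a'\le\bigl(m(z+s\gamma)-m(z)\bigr)/s\le a\quad\text{for all }z\in E,\ s>0,$$
and satisfies $f(X^\gamma)Tu=Tf(X^\gamma)u=u$ for $u\in\B(m)$.
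\end{lemma}

\begin{proof}
Let $U\supset[a',a]$ be an open interval without critical numbers. The
function $1/f(e^{2\pi b\xi})$ is holomorphic and decays exponentially in the
strip $2\pi\Im\xi\in U$. Integrating along a horizontal line in this strip,
put
$$k(s)=\int\frac{\e(-s\xi)}{f(e^{2\pi b\xi})}\,d\xi,\qquad
T=\int_\R k(s)\,\pi(s\gamma)\,ds.$$
Then $k(s)=O(e^{cs})$ for every $c\in U$. The operator $\pi(s\gamma)$
translates $|Vu|$ by $s\gamma$, so its norm in $\B(m)$ is at most
$\max(e^{-a's},e^{-as})$. Hence $T$ is bounded in $\B(m)$. Adding a function
of $\lan z,\gamma\ran$ to $m$ does not change the slopes along $\gamma$, so
$T$ is defined on $f(X^\gamma)\B(m)$ too.

For $v\in\G$, the function $F(s)=(\pi(s\gamma)u)(v)$ is entire and is
$O(e^{-a'\Re s}+e^{-a\Re s})$ in horizontal strips. If $f=\sum f_jX^j$, both
identities read
$$\int_\R k(s)\sum_jf_j\,F(s-ijb)\,ds=F(0).$$
This holds for $F(s)=\e(s\xi)$ with $\xi$ in the strip. By Fourier inversion,
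it holds for $F(s)e^{-\varepsilon s^2}$. Let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{DIV}
For $a\in\C$, multiplication by $d=e^{2\pi x_1/b}-e^{2\pi a/b}$ is surjective
on $\G^*_n$. Its kernel is
$\bigoplus_{k\in\Z}\delta_{a+ibk}\otimes\G^*_{n-1}$.
\end{lemma}

\begin{proof}
Let $a_k=a+ibk$. It suffices to show that the sequence of Fr\'echet spaces
$$0\to\G_n\stackrel{d}{\longrightarrow}\G_n\to\prod_{k\in\Z}\G_{n-1}\to0,$$
where the last map is the restriction to the hyperplanes $x_1=a_k$, is exact.
Every horizontal strip contains finitely many $a_k$, and $|d|$ is bounded
below in it away from these points. This gives the exactness in the middle.

Let $\phi(x)=e^{-x^2}\sinh(\pi x/b)/(\pi x/b)$. Given $c_k\in\G_{n-1}$, the
function
$$u_k=c_k(x_2,\dots,x_n)\,\phi(x_1-a_k)\,e^{-iN_k(x_1-a_k)}$$
equals $c_k$ at $x_1=a_k$ and vanishes at the other $a_l$. Take real $N_k$ of
the same sign as $\Im a_k$, and so large that the norm of $u_k$ with
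$N=|\Im a_k|-1$ is less than $2^{-|k|}$. Then $\sum u_k$ converges in $\G_n$.
This proves the surjectivity.
\end{proof}

\section{Finiteness theorem}

\begin{theorem}\label{FIN}
If $M$ is holonomic, then all spaces $\Ext^i_A(M,\G^*)$ have at most
countable dimension over $\C$.
\end{theorem}

The proof occupies this section. We can assume that $M=A/I$. Let $\Sigma$ be
the fan from Section 1.2. By a {\em weight}, we mean a function $m:E\to\R$
that is linear on each cone of $\Sigma$. We will repeatedly use that
\begin{equation}\label{hoff}
\dist(z,\sigma\cap\sigma')\le C\bigl(\dist(z,\sigma)+\dist(z,\sigma')\bigr)
\end{equation}
for polyhedral cones $\sigma,\sigma'$.

\subsection{Weighted complexes}
Let $\Delta$ be a polytope with vertices in $L$ and the normal fan $\Sigma$.
Put $h(z)=\max_{\gamma\in\Delta}\lan z,\gamma\ran$. The graded algebra
$$S=\bigoplus_{k\ge0}S_k,\qquad S_k=\mathrm{span}\{X^\gamma:\gamma\in k\Delta\},$$
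is generated by finitely many monomials, so it is Noetherian. Choose a
resolution $F_\bullet$ of the graded $S$-module $\bigoplus_kS_k\cdot1$, where
$1\in M$, by finitely generated graded free modules.

Dilating $\Delta$, we can assume that the face dual to each $\sigma\in\Sigma$
has a point of $L$ in its relative interior. Let $y_\sigma\in S_1$ be the
corresponding monomial. The part of degree zero of $S[y_\sigma^{-1}]$ is
$A_\sigma$. That of $F_\bullet[y_\sigma^{-1}]$ is a free resolution of
$M_\sigma$.

For a weight $m$, the space $\bigoplus_{k\in\Z}\B(m+k\kappa h)$ is a graded
$S$-module by Lemma \ref{MOD}(ii). Put
$$K(m)\equal\Hom_{\mathrm{gr}\,S}\Bigl(F_\bullet,\
\bigoplus_k\B(m+k\kappa h)\Bigr).$$
This is a complex of Banach spaces. Each of its terms is a finite sum of
spaces $\B(m+k\kappa h)$. The local counterpart of $\B(m)$ is
$$\B_\sigma(m)\equal\bigcup_N\B\bigl(m+N\dist(\,\cdot\,,\sigma)\bigr).$$
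It is an $A_\sigma$-module, and it depends only on the restriction of $m$ to
$\sigma$. The element $y_\sigma$ is invertible on
$\bigoplus_k\B_\sigma(m+k\kappa h)$. So if we replace $\B$ by $\B_\sigma$ in
the definition of $K(m)$, we obtain a complex that computes
$\Ext^*_{A_\sigma}(M_\sigma,\B_\sigma(m))$. For $\sigma=\{0\}$, this gives
\begin{equation}\label{colim}
\Ext^i_A(M,\G^*)=\varinjlim_mH^i(K(m)).
\end{equation}

Let $\sigma_1,\sigma_2,\dots$ be the maximal cones. The \v Cech complex
\begin{equation}\label{cech}
0\to\B(m)\to\bigoplus_i\B_{\sigma_i}(m)\to
\bigoplus_{i<j}\B_{\sigma_i\cap\sigma_j}(m)\to\cdots
\end{equation}
is exact. Indeed, by Lemma \ref{MOD}(i) it is a retract of the same complex
formed with the spaces $e^mL^\infty(E)$. The latter has the contracting
homotopy given by the characteristic functions of the cones $\sigma_i$. This
homotopy respects the growth conditions due to (\ref{hoff}).

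\subsection{Changing one slope}
For every ray $\rho\in\Sigma$, fix a nonzero $\gamma_\rho\in L\cap\rho$. By
Proposition \ref{BFUN}, there is a Laurent polynomial $f_\rho$, containing
both positive and negative powers, such that
\begin{equation}\label{frho}
f_\rho(X^{\gamma_\rho})M_\sigma\subset J_\sigma M_\sigma
\quad\text{for all isotropic }\sigma\supset\rho.
\end{equation}
Let $\psi_\rho$ be the weight equal to $1$ at $\gamma_\rho$ and to $0$ on the
other rays.

\begin{proposition}\label{SLOPE}
If $m(\gamma_\rho)$ is not critical for $f_\rho$, then the embedding
$K(m-\delta\psi_\rho)\subset K(m)$ is a quasi-isomorphism for small
$\delta>0$.
\end{proposition}

\begin{proof}
We omit the index $\rho$ and put $a=m(\gamma)$. Take $\delta$ such that
$[a-\delta,a]$ has no critical numbers. Let
$Q_\sigma=\B_\sigma(m)/\B_\sigma(m-\delta\psi)$. Due to (\ref{cech}), it
suffices to show that
\begin{equation}\label{vanish}
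\Ext^*_{A_\sigma}(M_\sigma,Q_\sigma)=0\quad\text{for all }\sigma\in\Sigma.
\end{equation}
If $\sigma\not\supset\rho$, then $Q_\sigma=0$. Let $\sigma\supset\rho$, and
let $Z_1$ be the generator of $J_\sigma$ corresponding to $\rho$. Then
$Z_1\B_\sigma(m)=\B_\sigma(m-c\psi)$, where $c>0$ does not depend on
$\sigma$. We take $\delta\le c$, so that $Q_\sigma$ is a module over
$\bar A=A_\sigma/Z_1A_\sigma$.

If $\sigma$ is isotropic, put $\varphi=f(X^\gamma)\in A_\sigma$. This element
is central in $\bar A$, because $\bar A$ is spanned by monomials orthogonal
to $\gamma$. If $\sigma$ is not isotropic, put $\varphi=1$. In both cases,
$\varphi M_\sigma\subset J_\sigma M_\sigma$ by (\ref{frho}) and Proposition
\ref{BFUN}.
\smallskip

{\em Step 1: $\varphi$ is bijective on $Q_\sigma$.} Let $\sigma$ be
isotropic. Replace $m$ and $\psi$ by linear functions that agree with them on
$\sigma$. Put $\psi_\pm=\max(\pm\psi,0)$ and $r(z)=\dist(z,\sigma+\R\gamma)$,
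and let
$$\B^+=\bigcup_N\B(m+Nr),\qquad\B^-=\bigcup_N\B(m-\delta\psi_++Nr).$$
Since $\sigma=(\sigma+\R\gamma)\cap\{\psi\ge0\}$, the distance to $\sigma$ is
comparable to $r+\psi_-$. Therefore
\begin{align*}
\B_\sigma(m)&=\bigcup_N\B(m+N\psi_-+Nr),\\
\B_\sigma(m-\delta\psi)&=\bigcup_N\B(m-\delta\psi_++N\psi_-+Nr).
\end{align*}
By Lemma \ref{MOD}(i), the sum of $\B^+$ and $\B_\sigma(m-\delta\psi)$ is
$\B_\sigma(m)$, and their intersection is $\B^-$. Thus $Q_\sigma=\B^+/\B^-$.

The isotropy gives $|\lan z,\gamma\ran|\le Cr(z)$, so $\varphi$ preserves
$\B^+$ and $\B^-$. The function $r$ is constant along $\gamma$. Hence all
functions used to define $\B^\pm$ have slopes in $[a-\delta,a]$ along
$\gamma$. By Lemma \ref{WH}, $\varphi$ is bijective on both spaces.
\smallskip

{\em Step 2: if $H$ is a $J_\sigma$-torsion $\bar A$-module on which
$\varphi$ is bijective, then $\Ext^*_{A_\sigma}(M_\sigma,H)=0$.} Since $Z_1$
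is injective on $M_\sigma\subset M$, this group equals $\Ext^*_{\bar A}(N,H)$
for $N=M_\sigma/Z_1M_\sigma$. The Rees algebra of $J_\sigma$ is generated by
finitely many monomials, so it is Noetherian and $J_\sigma$ has the
Artin--Rees property. Hence $H$ has a resolution by $J_\sigma$-torsion
injective $\bar A$-modules. Any homomorphism from the cyclic module $N$ to
such a module kills $J_\sigma^kN\supset\varphi^kN$ for some $k$. So $\varphi$
is locally nilpotent on $\Ext^*_{\bar A}(N,H)$. It is also bijective there,
and the group vanishes.
\smallskip

{\em Step 3.} We prove (\ref{vanish}) by induction on $\dim\sigma$. Consider
the local cohomology complex
$$C^\bullet:\quad Q_\sigma\to\bigoplus_iQ_\sigma[Z_i^{-1}]\to
\bigoplus_{i<j}Q_\sigma[Z_i^{-1},Z_j^{-1}]\to\cdots.$$
By Lemma \ref{MOD}(ii) and (\ref{hoff}), its summands are the modules
$Q_{\sigma'}$ for the faces $\sigma'$ of $\sigma$. By Step 1, $\varphi$ is
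bijective on all of them. The complex becomes exact when any $Z_i$ is
inverted, so its cohomology is $J_\sigma$-torsion. Step 2 now gives
$R\Hom_{A_\sigma}(M_\sigma,C^\bullet)=0$. For the proper faces,
$$\Ext^*_{A_\sigma}(M_\sigma,Q_{\sigma'})
=\Ext^*_{A_{\sigma'}}(M_{\sigma'},Q_{\sigma'})=0$$
by the flatness of localization and the induction hypothesis. This leaves
(\ref{vanish}) for $\sigma$.
\end{proof}

\subsection{Taking the limit}
Let $m$ be a weight such that $m(\gamma_\rho)$ is not critical for any
$\rho$. Applying Proposition \ref{SLOPE} to the rays one after another, we
find a weight $m_0\le m-c|z|$ with $c>0$ such that $\iota:K(m_0)\to K(m)$ is
a quasi-isomorphism. It is compact in each degree by Lemma \ref{MOD}(iii).

Let $\mathcal Z^i$ denote the cocycles and $d$ the differential. The map
$$\iota+d:\ \mathcal Z^i(K(m_0))\oplus K^{i-1}(m)\to\mathcal Z^i(K(m))$$
is surjective. By the theorem of L.~Schwartz on compact perturbations of
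surjections, the image of $d$ has finite codimension. Thus
$\dim H^i(K(m))<\infty$.

The critical numbers are discrete, so there is a cofinal sequence of such
weights $m$. Theorem \ref{FIN} follows from (\ref{colim}). \qed

\section{Modular duality}

\subsection{Main theorem}
Put $\Sol=\Hom_A(\,\cdot\,,\G^*)$ and $\Sol'=\Hom_{A'}(\,\cdot\,,\G^*)$.

\begin{theorem}\label{MAIN}
Let $M$ be a holonomic $A$-module.

(i) $\Ext^i_A(M,\G^*)=0$ for $i>0$.

(ii) The $A'$-module $\Sol(M)$ is holonomic, and
$\rk_\Lambda\Sol(M)=\rk_\Lambda M$ for every rational Lagrangian subspace
$\Lambda$.

(iii) The evaluation map $M\to\Sol'(\Sol(M))$ is an isomorphism.

The same holds with $A$ and $A'$ interchanged. Thus $\Sol$ and $\Sol'$ are
mutually inverse anti-equivalences of the categories of holonomic modules.
\end{theorem}

\begin{proof}
We begin with a remark. Let $H$ be a module of countable dimension over a
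ring of Laurent polynomials. It is the union of a chain of finitely generated
submodules. Outside a countable union of hypersurfaces, all successive
quotients of this chain are locally free. At such a {\em very general} point,
the fiber of $H$ has dimension $\rk H$, and the higher $\Tor$ groups vanish.

Fix $\Lambda$. Using $Sp(E)$, we can assume that $\Lambda=0\oplus\R^n$ and
$L'\cap\Lambda=0\oplus\Z^n$. By duality, the projection of $L$ to the first
summand of $E$ is then $\Z^n$. For $a\in\C^n$, consider the Koszul cochain
complex $\mathrm{Kos}_a(\G^*)$ of the operators
$e^{2\pi x_j/b}-e^{2\pi a_j/b}\in A'$. Applying Lemma \ref{DIV} to the
variables in turn, we see that its only cohomology is
$$H^0=\bigoplus_{k\in\Z^n}\C\,\delta_{a+ibk}\ \cong\ A\otimes_{O_\Lambda}\C_a.$$
Here $\C_a$ is the evaluation at $a$. Therefore
\begin{equation}\label{fibers}
\mathrm{Kos}_a\bigl(R\Hom_A(M,\G^*)\bigr)\ \cong\
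R\Hom_A(M,A)\otimes^{L}_{O_\Lambda}\C_a.
\end{equation}

Take $a$ very general for the cohomology of both $R\Hom$ complexes. This is
possible by Theorem \ref{FIN}, since we remove only countably many analytic
hypersurfaces from $\C^n$. The cohomology of the left-hand side of
(\ref{fibers}) in degree $n+i$ has dimension $\rk_\Lambda\Ext^i_A(M,\G^*)$.
By Corollary \ref{DUAL}, the right-hand side has cohomology only in degree
$n$, of dimension $\rk_\Lambda M$. Since $\Lambda$ is arbitrary, Lemma
\ref{BERN} gives (i) and Proposition \ref{RANKS} gives (ii).

Our assumptions are symmetric under $(L,b)\leftrightarrow(L',1/b)$. So the
functor $\Sol'\circ\Sol$ is exact and preserves the ranks. It suffices to
check (iii) for simple $M$. In this case $\Sol(M)\ne0$, so the evaluation map
is nonzero and hence injective. All ranks of its cokernel vanish.
\end{proof}

If $u\in\G^*$ and $Au$ is holonomic, then $A'u$ is a subquotient of
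$\Sol(Au)$. This proves (a) from the Introduction.

\subsection{The covariant functor}
Let $N$ be a holonomic left module over $\bA(L,-\tau)$, that is, a holonomic
right $A$-module. Then $N=DM$ for a holonomic $M$, and
$N\otimes^L_A\G^*=R\Hom_A(M,\G^*)[n]$. So
$$\fS(N)\equal\Tor^A_n(N,\G^*)=\Sol(M),$$
and the other $\Tor$ groups vanish. With $\theta=-\tau$, the functor $\fS$ is
an equivalence from the holonomic modules over $\bA(L,\theta)$ to those over
$\bA(L',-1/\theta)$. It is defined for all $\theta\notin\Q$ except the
positive ones. For these, we use the inverse of the functor at $-1/\theta$.

In the standard case, $\bA(L,\theta+1)\cong\bA(L,\theta)$. We obtain the
following.

\begin{corollary}\label{ORBIT}
Up to a $\C$-linear equivalence, the category of holonomic
$\bA(\Z^{2n},\theta)$-modules depends only on the $SL_2(\Z)$-orbit of
$\theta\in\C\setminus\Q$. \qed
\end{corollary}

We turn to restrictions. Let $(0,\mu)\in L$ and $(0,\mu')\in L'$ be the
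primitive vectors of one ray, and let $H\subset\C^n$ be a hyperplane
$(\mu,x)=\mathrm{const}$. Put
$$d=X_\mu-X_\mu|_H,\qquad d'=X'_{\mu'}-X'_{\mu'}|_H.$$
Let $A^H\subset A$ be the centralizer of $X_\mu$, and $A_H=A^H/(d)$. Define
$A'_H$ similarly. These two algebras act in $\G^*(H)\cong\G^*_{n-1}$ as the
quantum tori of the mutually dual lattices $(L\cap\mu^\perp)/\Z\mu$ and
$(L'\cap\mu^\perp)/\Z\mu'$, where we write $\mu$ for $(0,\mu)$. For holonomic
$N$, the kernel and the cokernel of $d$ on $N$ are holonomic over $A_H$. This
is proved in \cite{Sab} for the standard lattice; the general case follows by
passing to a sublattice of finite index.

\begin{proposition}\label{OPER}
(i) The functor $\fS$ commutes with the symplectic automorphisms of $L$. For
a linear form $u:E\to\C$, it takes the twist by
$X^\gamma\mapsto\e(u(\gamma))X^\gamma$ to the twist by
$X'^{\,\gamma}\mapsto\e(u(\gamma)/\tau)X'^{\,\gamma}$.

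(ii) It commutes with external products.

(iii) $\fS(\ker d)\cong\ker d'$ and $\fS(\coker d)\cong\coker d'$, where $d$
acts on $N$ and $d'$ acts on $\fS(N)$.
\end{proposition}

\begin{proof}
In (i), the automorphisms of $A$ and $A'$ are implemented by one and the same
operator in $\G^*$. It is the operator from Section 2.1 in the first case,
and $\pi(z)$ for a suitable complex $z$ in the second.

For (ii), the map $\Sol(M_1)\otimes\Sol(M_2)\to\Sol(M_1\boxtimes M_2)$ is
injective. Both sides have the same rank for every product of Lagrangian
subspaces. So the cokernel is zero by Lemma \ref{BERN}.

For (iii), apply Lemma \ref{DIV} with $x_1=(\mu',x)$. It says that the
complex $[\G^*\stackrel{d'}{\to}\G^*]$, placed in degrees $-1,0$, is
quasi-isomorphic to $A\otimes_{A^H}\G^*(H)[1]$. Tensoring with $N$, we obtain
\begin{equation}\label{restr}
[\fS(N)\stackrel{d'}{\to}\fS(N)]\,[n]\ \cong\
[N\stackrel{d}{\to}N]\otimes^L_{A_H}\G^*(H)\,[1].
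\end{equation}
Only $\Tor_{n-1}$ contributes to the right-hand side.
\end{proof}

\subsection{Hypergeometric systems}
Consider the standard case. For $n=1$ and $\bA=\bA(\Z^2,\theta)$, the
{\em basic modules} are $\bA/\bA(X-1)$ and
$\mathcal P(\theta)=\bA/\bA(1-X-\Gamma)$. They correspond to the
delta-function and to the $q$-exponential function $1/(X;q)_\infty$.

\begin{corollary}\label{HYPER}
Let $N$ be obtained from the basic modules by a finite sequence of the
operations from Proposition \ref{OPER}. Then $\fS(N)$ is obtained from the
basic modules at $-1/\theta$ by the same sequence of operations, with every
parameter $\e(u)$ replaced by $\e(u/\tau)$.
\end{corollary}

\begin{proof}
Only the basic modules have to be checked. The first is covered by Lemma
\ref{DIV}. The module $\fS(\mathcal P(-\tau))$ is the kernel of $1-X-\Gamma$
in $\G^*$. Let $\Phi_b$ be Faddeev's dilogarithm \cite{Fa,SS}. It satisfies
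$$\Phi_b(x-ib^{\pm1}/2)=(1+e^{2\pi b^{\pm1}x})\,\Phi_b(x+ib^{\pm1}/2).$$
The function $1/\Phi_b(x-i(b+b^{-1})/2)$ is holomorphic for $\Im x>0$ and
grows at most exponentially in horizontal strips. Integration against it over
$\R+i0$ gives a nonzero element of $\G^*$ killed by both $1-X-\Gamma$ and
$1-X'-\Gamma'$. So there is a nonzero map
$\mathcal P(1/\tau)\to\fS(\mathcal P(-\tau))$.

Both modules have rank one for each of the three lines spanned by $(1,0)$,
$(0,1)$ and $(1,-1)$. Such a module is simple. Indeed, given a submodule,
either it or the quotient has rank zero for two of these lines, and so
vanishes by Lemma \ref{BERN}. Hence our map is an isomorphism.
\end{proof}

The tensor product is a restriction of the external product to the diagonal.
Summation over a variable is a Fourier transform followed by a restriction.
Thus the corollary covers the systems attached to $q$-hypergeometric multiple
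sums, such as the Gelfand--Zetlin sums for the $q$-Whittaker functions of
$GL_n$ from \cite{GLO}.

\section{Nil-DAHA}

Let $R\subset\R^n$ be a reduced irreducible root system with rational inner
products and the Weyl group $W$. Put $\nu_\alpha=(\alpha,\alpha)/2$. Let $B$
be a lattice between the root lattice and the weight lattice. Its dual $B^*$
is such a lattice for $R^\vee$. We take $L=B\oplus B$, so that
$L'=B^*\oplus B^*$. Let $\bA=\bA(L,\theta)$ and
$O=\mathrm{span}\{X_\mu,\ \mu\in B\}$.

For an affine root $a=[\alpha,j\nu_\alpha]$, where $j\in\Z$, put
$$X_a=\e(j\nu_\alpha\theta)X_\alpha,\qquad s_a=\Gamma_{j\alpha}s_\alpha,\qquad
\partial_a=(1-X_a)^{-1}(1-s_a).$$
The {\em nil-DAHA} $\HH(R,B,\theta)$ is generated by $\bA\rtimes W$ and all
$\partial_a$. It is the algebra of \cite[Section 2.5]{Ch}, where
$\overline T_i=-\partial_i$ for the simple affine roots. Its defining
relations are
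\begin{equation}\label{nilrel}
\partial_i^2=\partial_i,\qquad
\partial_if=s_i(f)\partial_i+\partial_i(f)\quad\text{for }f\in O,
\end{equation}
the braid relations, and the rules of conjugation by the elements of length
zero in the extended affine Weyl group.

We call an $\HH$-module {\em holonomic} if it is holonomic over $\bA$. For
instance, so are the modules induced from finite dimensional representations
of the affine nil-Hecke subalgebra, since they are finitely generated over
$O$. They govern the spectral equations of the $q$-Whittaker functions.

\subsection{Descent}

\begin{lemma}\label{DESC}
The action of $\bA\rtimes W$ in a module $N$ extends to $\HH$ if and only if
$s_a$ acts trivially on $\Tor^O_*(O/(1-X_a),N)$ for every affine root $a$.
The extension is unique and functorial.
\end{lemma}

\begin{proof}
Write $s=s_a$, $\partial=\partial_a$, $d=1-X_a$ and $\tilde s=-X_a^{-1}s$.
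Then $\tilde s^2=1$ and $sd=d\tilde s$. The $\Tor$ groups are the kernel and
the cokernel of $d:(N,\tilde s)\to(N,s)$. So the condition means that $d$ is
a bijection between the $(-1)$-eigenspaces. In $\HH$, we have
$$d\partial=1-s,\qquad\partial d=1-\tilde s,\qquad\tilde s\partial=-\partial.$$
Hence the condition is necessary, and $\partial v$ must be the unique vector
such that $\tilde s\partial v=-\partial v$ and $d\partial v=(1-s)v$.

Conversely, define $\partial$ in this way. The uniqueness gives
(\ref{nilrel}) and the rules of conjugation. It remains to show that
$C=\partial_i\partial_j\cdots-\partial_j\partial_i\cdots$, with $m=m_{ij}$
factors in each product, is zero on $N$.

Let $w$ be the longest element of $\lan s_i,s_j\ran$. Let $P=\prod(1-X_a)$,
the product over the positive roots of this subsystem. Using only
(\ref{nilrel}) and $s_k=1-d_k\partial_k$, the expressions
$$Cf-w(f)C\qquad\text{and}\qquad(s_is_j\cdots-s_js_i\cdots)-(-1)^mPC$$
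reduce to $O$-linear combinations of reduced words in
$\partial_i,\partial_j$ of length less than $m$. In $\HH$, both expressions
vanish and these words are independent over $O$. So all coefficients are
zero, and the relations $Cf=w(f)C$ and $PC=0$ hold on $N$.

Next, $\partial_iC=C(1-\partial_k)$, where $\partial_k$ is the last factor of
$\partial_j\partial_i\cdots$; similarly for $\partial_j$. Thus $CN$ is stable
under $O,\partial_i,\partial_j$. By (\ref{nilrel}), its annihilator in $O$ is
stable under $\partial_i$ and $\partial_j$. This ideal contains
$\bar P=\prod(1-X_a^{-1})$, which is $P$ times a unit. By Demazure's formula,
the product $(1-\partial_i)(1-\partial_j)\cdots$ of $m$ factors sends $f$ to
$\sum_vv(f/\bar P)$, where $v$ runs over $\lan s_i,s_j\ran$. Taking
$f=\bar P$, we see that the annihilator contains $2m$. Hence $CN=0$.
\end{proof}

\subsection{Langlands duality}

\begin{theorem}\label{LANG}
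For every $\theta\in\C\setminus\Q$, the categories of holonomic modules over
$\HH(R,B,\theta)$ and over $\HH(R^\vee,B^*,-1/\theta)$ are equivalent. On the
underlying modules over the quantum tori, the equivalence is $\fS$.
\end{theorem}

\begin{proof}
By symmetry, we can assume that $\theta=-\tau$ with $\tau=b^2$, $\Re b>0$.
For a holonomic $\bA\rtimes W$-module $N$, let $w\in W$ act on
$N\otimes^L_A\G^*$ as $\mathrm{sgn}(w)\,w\otimes w$. This makes $\fS$ an
equivalence between the categories of holonomic $W$-equivariant modules. We
must show that $N$ satisfies the condition of Lemma \ref{DESC} if and only if
$\fS(N)$ does.

For $\alpha\in R$ and $j,l\in\Z$, consider the hyperplane and the affine
roots
$$H=\{x:\ (\alpha,x)=i(j\nu_\alpha b+l/b)\},\qquad a=[\alpha,j\nu_\alpha],
\qquad a'=[\alpha^\vee,-l/\nu_\alpha].$$
Both $X_a$ and $X'_{a'}$ equal $1$ on $H$. So the elements $d$ and $d'$
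attached to $H$ in Section 4.2 define connected components of the smooth
divisors $X_a=1$ and $X'_{a'}=1$. All components, for all affine roots of
either system, arise in this way. The $\Tor$ groups in Lemma \ref{DESC} are
direct sums over the components. It therefore suffices to check that
(\ref{restr}) identifies the action of $s_{a'}$ on its left-hand side with
that of $s_a\otimes1$ on its right-hand side. Indeed, the functor $\fS$ for
$A_H$ is exact and faithful, so the $(-1)$-eigenspaces then vanish
simultaneously.

The reflection in $H$ acts in $\G^*$ as
$s_H=\Gamma_{-j\alpha}\Gamma'_{-l\alpha^\vee}s_\alpha$. Replace $N$ by a free
$\bA\rtimes W$-resolution and move $\Gamma_{j\alpha}$ across the tensor
product. We obtain
$$s_{a'}(v\otimes u)=-s_\alpha v\otimes\Gamma_{j\alpha}s_Hu
=-s_av\otimes s_Hu.$$
The operator $s_H$ fixes the elements $\delta_H\otimes\G^*(H)$, which
generate the kernel of $d'$ in $\G^*$ over $A$. In the $\Tor$ complex, the
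action on this kernel is multiplied by the unit $s_{a'}(d')/d'$, which equals
$-1$ modulo $d'$. The two signs cancel, and we are left with $s_a\otimes1$.
\end{proof}

{\bf Discussion.} Normalize the form by $\nu_\alpha=1$ for the short roots,
as in \cite{Ch}, and let $r$ be the value of $\nu_\alpha$ for the long roots.
The parameters attached to the short roots of $R$ and $R^\vee$ are then
$\e(\theta)$ and $\e(-1/r\theta)$. This is the relation between the levels in
the quantum Langlands correspondence. By Proposition \ref{OPER}(i), the
equivalence commutes with the conjugation by the Gaussian, which acts on $L$
by $(\nu,\mu)\mapsto(\nu,\mu+\nu)$.

We expect that it takes the spectral equations of the global $q$-Whittaker
function of $R$ to those of $R^\vee$, and that Theorem \ref{LANG} has a
counterpart for general $t$. Neither statement is proved here.

\begin{thebibliography}{DKKSS}

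\bibitem[BG]{BG} C.~Brookes and J.~Groves, {\em Modules over crossed products
of a division ring by a free abelian group I}, J. Algebra 229 (2000).

\bibitem[BS]{BS} R.~Bieri and R.~Strebel, {\em Valuations and finitely
presented metabelian groups}, Proc. London Math. Soc. 41 (1980).

\bibitem[BuF]{BuF} V.~Buslaev and A.~Fedotov, {\em On the difference equations
with periodic coefficients}, Adv. Theor. Math. Phys. 5 (2001).

\bibitem[Ch]{Ch} I.~Cherednik, {\em Whittaker limits of difference spherical
functions}, Int. Math. Res. Not. (2009).

\bibitem[DKKSS]{DKKSS} P.~Di Francesco, R.~Kedem, S.~Khoroshkin, G.~Schrader
and A.~Shapiro, {\em Ruijsenaars wavefunctions as modular group matrix
coefficients}, arXiv:2402.14214.

\bibitem[DV]{DV} L.~Di Vizio, {\em Local analytic classification of
$q$-difference equations with $|q|=1$}, J. Noncommut. Geom. 3 (2009).

\bibitem[Fa]{Fa} L.~Faddeev, {\em Discrete Heisenberg--Weyl group and modular
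group}, Lett. Math. Phys. 34 (1995).

\bibitem[GLO]{GLO} A.~Gerasimov, D.~Lebedev and S.~Oblezin, {\em On
$q$-deformed $\mathfrak{gl}_{\ell+1}$-Whittaker function I}, Comm. Math.
Phys. 294 (2010).

\bibitem[Gr]{Gr} K.~Gr\"ochenig, {\em Foundations of time-frequency analysis},
Birkh\"auser, 2001.

\bibitem[GW]{GW} S.~Garoufalidis and C.~Wheeler, {\em Modular $q$-holonomic
modules}, arXiv:2203.17029.

\bibitem[KLS]{KLS} S.~Kharchev, D.~Lebedev and M.~Semenov-Tian-Shansky, {\em
Unitary representations of $U_q(\mathfrak{sl}(2,\R))$, the modular double and
the multiparticle $q$-deformed Toda chains}, Comm. Math. Phys. 225 (2002).

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, {\em Holomorphic Floer theory
I: exponential integrals in finite and infinite dimensions},
arXiv:2402.07343.

\bibitem[Lo]{Lo} G.~Lonergan, {\em A remark on descent for Coxeter groups},
arXiv:1707.01156.

\bibitem[Ri]{Ri} M.~Rieffel, {\em $C^*$-algebras associated with irrational
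rotations}, Pacific J. Math. 93 (1981).

\bibitem[RSZ]{RSZ} J.-P.~Ramis, J.~Sauloy and C.~Zhang, {\em Local analytic
classification of $q$-difference equations}, Ast\'erisque 355 (2013).

\bibitem[Sab]{Sab} C.~Sabbah, {\em Syst\`emes holonomes d'\'equations aux
$q$-diff\'erences}, in: $D$-modules and microlocal geometry (Lisbon, 1990),
de Gruyter, 1993.

\bibitem[Sau]{Sau} J.~Sauloy, {\em Syst\`emes aux $q$-diff\'erences singuliers
r\'eguliers: classification, matrice de connexion et monodromie}, Ann. Inst.
Fourier 50 (2000).

\bibitem[SS]{SS} G.~Schrader and A.~Shapiro, {\em On $b$-Whittaker functions},
arXiv:1806.00747.

\bibitem[Te]{Te} J.~Tevelev, {\em Compactifications of subvarieties of tori},
Amer. J. Math. 129 (2007).

\end{thebibliography}
\end{document}
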